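\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{cor}[theorem]{{\sc Corollary}}
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{prop}[theorem]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\sc Remark}}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}

\begin{document}
\title[Variance bounds and the Zigzag conjecture]{On variance bounds from certificates and the upper bound in the Zigzag conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

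\begin{abstract}
Let $a$ be the largest integer for which the expected number of independent $a$-sets in $G(n,1/2)$ is at least one, and write this expectation as $n^{\theta}$. We prove that the chromatic number of $G(n,1/2)$ has variance at most $n^{\max(\theta,1-\theta)+o(1)}$. This establishes the concentration half of the Zigzag conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith. It improves the bound of Shamir and Spencer (1987) by a power of $n$ whenever $\theta$ stays away from $0$ and $1$, and gives intervals as short as $n^{1/4+o(1)}$. The main tool is a general inequality on the discrete cube, which bounds the variance of an optimum by the logarithm of the expected number of its certificates.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\subsection{Motivation}
Let $\chi_n$ be the chromatic number of $G(n,1/2)$. Throughout, $\log$ has base $2$ and $\ln$ has base $e$, and ``whp'' means with probability tending to one. Bollob\'as \cite{Bol88} showed that $\chi_n\sim n/(2\log n)$ whp. The size of the fluctuations is an old question of Erd\H{o}s and Bollob\'as, see \cite{Bol04}. Shamir and Spencer \cite{SS} proved that they are of order at most $\sqrt n$, and Alon improved this to $\sqrt n/\log n$ (see \cite{Scott}). As far as we know, no better upper bound has been obtained.

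Heckel \cite{H21} and Heckel and Riordan \cite{HR} proved that the fluctuations reach $n^{1/2-o(1)}$ for infinitely many $n$. Such $n$ are, however, expected to be exceptional. Put
\[
\mu_s:=\binom ns2^{-\binom s2},\quad a:=\max\{s:\mu_s\ge1\},\quad \theta_n:=\frac{\ln\mu_a}{\ln n},\quad\lambda_n:=\max(\theta_n,1-\theta_n).
\]
As $n$ grows, $\theta_n$ repeatedly climbs from about $0$ to about $1$ and then drops back. The \textit{Zigzag conjecture} of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith, stated in \cite{HR}, has two halves:
\begin{enumerate}[(Z1)]
\item There are intervals of length $n^{\lambda_n/2+o(1)}$ that contain $\chi_n$ whp.
\item For fixed $\eps>0$, intervals of length $n^{\lambda_n/2-\eps}$ contain $\chi_n$ with probability $o(1)$.
\end{enumerate}
(In \cite{HR} the integer $a$ is defined by an explicit formula, which changes $\lambda_n$ by $o(1)$.) The closest earlier work towards (Z1) is that of Heckel and Panagiotou \cite{HP}, who treat colourings with classes of bounded size. For classes of size at most $a-2$ they prove two-point concentration in $G(n,m)$. For classes of size at most $a-1$, and $\theta_n$ not too small, they locate the optimum in an explicit interval of length $O(n^{0.99})$.

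\subsection{Results and contributions of this work}
We prove (Z1). Our point of departure is the treatment of Malliavin calculus on product spaces by D\"obler \cite{Doe}, building on \cite{DH}. There the Hoeffding decomposition serves as the chaos decomposition, and this yields an exact account of the loss in the Efron--Stein inequality. A component of order $p$ is counted $p$ times, and the overcounting disappears when each gradient is replaced by its prediction from the coordinates seen so far.

For the chromatic number, the gradient is carried by the monochromatic pairs of an optimal colouring. We show that these pairs are nearly unpredictable when the expected number of colourings with about $\chi_n$ colours is not too large. Our contributions are
\begin{enumerate}[1)]
\item a variance bound and a noise sensitivity bound for monotone functions with certificates (Theorem \ref{varthm}),
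\item a companion bound that locates the mean of such a function from an exponentially small probability (Proposition \ref{boost}),
\item the estimate $\Var(\chi_n)\le n^{\lambda_n+o(1)}$, which gives (Z1), and the instability of optimal colourings under polynomially small noise (Theorem \ref{main}),
\item concentration of $\chi_n$ on $o(\sqrt n/\log n)$ values, which improves Alon's bound also at the peaks of the zigzag (Proposition \ref{alln}).
\end{enumerate}
We do not prove (Z2).

Certificates entered concentration theory through Talagrand \cite{Tal}, whose bound depends on their size rather than on their expected number. For Gaussian fields, a nearly tight first moment bound is known to force superconcentration, see Chatterjee \cite{Cha} and Ding, Eldan and Zhai \cite{DEZ}. Our entropy argument is akin to those used for all-or-nothing transitions, as in \cite{NZ}. The combination of a weak second moment bound with concentration goes back to Frieze \cite{Fri}.

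Section \ref{theory} contains the general inequalities and Section \ref{chrom} applies them to the chromatic number. The required first and second moment estimates are stated in Proposition \ref{moments} and proved in Section \ref{appendix}.

\section{Certificates on the discrete cube}\label{theory}
\subsection{Setup and notation}
Let $\X=(X_1,\dots,X_N)$ be uniform on $\{0,1\}^N$ and let $\F_i:=\sigma(X_1,\dots,X_i)$. Write $F=\sum_{M\subseteq[N]}F_M$ for the Hoeffding decomposition of $F=F(\X)$. The gradient $D_iF:=F-\E[F\mid X_j,j\neq i]$ satisfies
\[
D_iF=\sum_{M\ni i}F_M\quad\text{and}\quad\E[D_iF\mid\F_i]=\sum_{\max M=i}F_M .
\]
By orthogonality (see \cite[Section 2]{Doe}),
\begin{equation}\label{varid}
\sum_i\E[(D_iF)^2]=\sum_M|M|\,\E[F_M^2],\qquad\sum_i\E\bigl[\E[D_iF\mid\F_i]^2\bigr]=\Var(F).
\end{equation}
Let $\X(t)$ arise from $\X$ by resampling each coordinate independently with probability $1-e^{-t}$. Mehler's formula reads
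\begin{equation}\label{mehler}
\E[F(\X(t))\mid\X]=\sum_Me^{-t|M|}F_M.
\end{equation}

Let $x^{i,0}$ and $x^{i,1}$ denote $x$ with its $i$-th coordinate set to $0$ and $1$. A map $x\mapsto S(x)\subseteq\{i:x_i=1\}$ is a \textit{certificate} for $F$ if
\begin{equation}\label{cert}
0\le F(x^{i,0})-F(x^{i,1})\le\one\{i\in S(x^{i,1})\}\quad\text{for all }x\text{ and }i.
\end{equation}
A \textit{cost} for $S$ is a real function $g$ on the range of $S$ such that
\[
\sum_{I\in\operatorname{range}(S)}2^{-|I|}e^{-g(I)}\le1 .
\]
For example, one may take for $g$ the logarithm of the expected number of sets in the range of $S$ on which $\X$ equals $1$. For the rest of this section we fix $F$, a certificate $S=S(\X)$ and a cost $g$.

\subsection{Unpredictability of the certificate}
Let $\P_\beta$ have density $e^{-\beta F}/\E[e^{-\beta F}]$ with respect to $\P$. We write $\KL$ for relative entropy and $\kl(p)$ for the relative entropy of a $p$-coin with respect to a fair coin. Recall that $2(p-\frac12)^2\le\kl(p)\le(2p-1)^2$.

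\begin{lemma}\label{key}
Let $0\le\beta\le1/4$ and $w_i:=\P_\beta(i\in S\mid\F_{i-1})$. Then
\[
\KL(\P_\beta\|\P)\le\beta^2\sum_i\E_\beta[w_i^2]\quad\text{and}\quad\Bigl(\frac{(1-\beta)^2}2-\beta^2\Bigr)\sum_i\E_\beta[w_i^2]\le\E_\beta[g(S)].
\]
\end{lemma}

\begin{proof}
Put $p_i:=\P_\beta(X_i=1\mid\F_{i-1})$ and $Y_j:=\E[e^{-\beta F(\X^{i,j})}\mid\F_{i-1}]$ for $j=0,1$, so that $p_i=Y_1/(Y_0+Y_1)$. By \eqref{cert},
\[
0\le Y_1-Y_0\le\beta\,\E\bigl[e^{-\beta F(\X^{i,1})}\one\{i\in S(\X^{i,1})\}\bigm|\F_{i-1}\bigr]=\beta w_i(Y_0+Y_1).
\]
Hence $0\le2p_i-1\le\beta w_i$. The first claim follows from the chain rule $\KL(\P_\beta\|\P)=\sum_i\E_\beta[\kl(p_i)]$.

Let $\pi$ be the law of $S$ under $\P_\beta$, and let $q_i:=\P_\beta(X_i=1\mid S,\F_{i-1})$. We compare the conditional law of $\X$ given $S$ with the uniform law on $\{x:x_i=1\text{ for all }i\in S\}$. The chain rule and Jensen's inequality give
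\begin{align}
\sum_i\E_\beta[\one\{i\notin S\}\kl(q_i)]&=\E_\beta\ln\frac{\P_\beta(\{\X\})}{\pi(S)2^{|S|-N}}=\KL(\P_\beta\|\P)+\E_\beta\ln\frac{2^{-|S|}}{\pi(S)}\notag\\
&\le\KL(\P_\beta\|\P)+\E_\beta[g(S)].\label{chain}
\end{align}
Since $X_i=1$ on $\{i\in S\}$, we have
\[
\E_\beta\bigl[\one\{i\notin S\}(q_i-\tfrac12)\bigm|\F_{i-1}\bigr]=p_i-\frac12-\frac{w_i}2\le-\frac{(1-\beta)w_i}2 .
\]
By the conditional Jensen inequality, the left side of \eqref{chain} is therefore at least $\frac12(1-\beta)^2\sum_i\E_\beta[w_i^2]$. Now insert the first claim into \eqref{chain}.
\end{proof}

\subsection{Variance, noise and the location of the mean}
\begin{theorem}\label{varthm}
We have $\Var(F)\le2\,\E[g(S)]$. Moreover, for all $t>0$,
\[
\E|S(\X)\cap S(\X(t))|\le4(1+1/t)\,\E[g(S)].
\]
\end{theorem}

\begin{proof}
Let $U_i:=\one\{i\in S(\X^{i,1})\}$, which does not depend on $X_i$. Then $\one\{i\in S\}=X_iU_i$, so for $\beta=0$ we have $w_i=\frac12\E[U_i\mid\F_{i-1}]$. By \eqref{cert}, $|D_iF|\le U_i/2$, and thus $|\E[D_iF\mid\F_i]|\le w_i$. The variance bound follows from \eqref{varid} and Lemma \ref{key}.

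The lemma holds for every ordering of the coordinates. A set $M\not\ni i$ precedes $i$ in a fraction $1/(|M|+1)$ of them. Averaging over orderings yields
\[
\sum_i\sum_M\frac{\E[(U_i)_M^2]}{|M|+1}\le8\,\E[g(S)].
\]
By \eqref{mehler}, $\E|S(\X)\cap S(\X(t))|\le\frac12\sum_i\sum_Me^{-t|M|}\E[(U_i)_M^2]$. Finally, $(m+1)e^{-tm}\le1+1/t$ for $m\ge0$.
\end{proof}

The next proof is Herbst's argument, in the form used for self-bounding functions \cite{BLM}.

\begin{prop}\label{boost}
Suppose that $F\ge0$ and $\P(F=0)>0$. Suppose also that $g(S)\le AF+b+b'\one_{\mathcal E}$, where $A,b,b'\ge0$ and the event $\mathcal E$ satisfies $b'\P(\mathcal E)\le\P(F=0)$. Then $\E[g(S)]\le A\E[F]+b+1$ and
\[
\E[F]\le(4+5A)\ln\frac1{\P(F=0)}+2(b+1).
\]
\end{prop}

\begin{proof}
Since $\P_\beta(\mathcal E)\le\P(\mathcal E)/\P(F=0)$, we have $\E_\beta[g(S)]\le A\E_\beta[F]+b+1$ for all $\beta\ge0$. Let $\Lambda(\beta):=-\ln\E[e^{-\beta F}]$. Then $\Lambda'=\E_\beta[F]$ and $\KL(\P_\beta\|\P)=\Lambda-\beta\Lambda'$. For $0<\beta\le1/4$, Lemma \ref{key} gives
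\[
(\Lambda/\beta)'=-\beta^{-2}\KL(\P_\beta\|\P)\ge-5\,\E_\beta[g(S)]\ge-5(A\Lambda'+b+1).
\]
Integrate over $(0,1/4]$, using $\Lambda(\beta)/\beta\to\E[F]$ as $\beta\downarrow0$ and $\Lambda(1/4)\le-\ln\P(F=0)$.
\end{proof}

\section{Concentration of the chromatic number}\label{chrom}
We index the coordinates by pairs of vertices, with $X_e=1$ if $e$ is a non-edge. A partition of a set of vertices is \textit{proper} if its classes are independent. We identify a partition of $[n]$ with the set $I$ of pairs lying within a class, so it is proper with probability $2^{-|I|}$.

For each graph $x$ on $[n]$, select an optimal colouring $S(x)$ by an arbitrary rule. Adding an edge raises the chromatic number by at most one, and only if the edge lies in $S(x)$. Thus $S$ is a certificate for $\chi_n$, and also for $(\chi_n-q)_+$ for any real $q$.

\begin{theorem}\label{main}
We have $\Var(\chi_n)\le n^{\lambda_n+o(1)}$. Moreover, uniformly in $t\in(0,1]$,
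\[
\E|S(\X)\cap S(\X(t))|\le n^{\lambda_n+o(1)}/t .
\]
\end{theorem}

Chebyshev's inequality now gives (Z1).

\begin{cor}[Upper bound in the Zigzag conjecture]\label{zigzag}
Whp, $|\chi_n-\E[\chi_n]|\le n^{\lambda_n/2+o(1)}$.
\end{cor}

When $\lambda_n\to1$ this says nothing new, but the following still applies.

\begin{prop}\label{alln}
There are intervals of length $o(\sqrt n/\log n)$ that contain $\chi_n$ whp.
\end{prop}

\begin{remark}
\begin{enumerate}[(a)]
\item Heckel and Riordan \cite{HR} show that, if $\theta_n\le1-\eps$, then for some $n'=(1+o(1))n$ any interval containing $\chi_{n'}$ with probability $0.9$ has length at least $n^{\theta_n/2-o(1)}$. So the exponent in Corollary \ref{zigzag}, as a function of $\theta$, is best possible on $[1/2,1)$. For $\theta<1/2$ its optimality remains conjectural.
\item Whp $|S(\X)|$ has order $n\log n$. By Theorem \ref{main}, resampling a fraction $n^{\lambda_n-1+\eps}$ of the pairs changes almost all monochromatic pairs, however the optimal colourings are selected.
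\end{enumerate}
\end{remark}

\subsection{Proof of Theorem \ref{main}}
The combinatorial input is the following statement.

\begin{prop}\label{moments}
Let $n\to\infty$ along a sequence with $\theta_n\to\theta\in(0,1)$, and put $\lambda:=\max(\theta,1-\theta)$. There are numbers $k^*=k^*(n)$ and a constant $C$ with the following properties.
\begin{enumerate}[{\normalfont(a)}]
\item Fix $\eps>0$ and let $L:=\lceil n^{\lambda+\eps}\rceil$. For large $n$ there is a family of partitions of $[n]$, called admissible, that contains all proper partitions with probability at least $1-2e^{-L}$. For every $q$, the expected number of proper admissible partitions with $q$ classes is at most $\exp\bigl(C((q-k^*)_++L)\log^2n\bigr)$.
\item $\P(\chi_n\le k^*+a^2)\ge\exp(-n^{\lambda+o(1)})$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Since $0\le\theta_n\le1+o(1)$, it suffices to argue along sequences with $\theta_n\to\theta\in[0,1]$. If $\theta\in\{0,1\}$, the claims follow from the vertex exposure bound $\Var(\chi_n)\le n$ and from $\E|S|=O(n\log n)$.

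Let $\theta\in(0,1)$ and $\eps>0$, and put $A:=(C+1)\log^2n$. Define $g:=A((q-k^*)_++L)$ on admissible partitions with $q$ classes, and $g:=n^2$ on all others. By part (a),
\[
\sum_I2^{-|I|}e^{-g(I)}\le ne^{-L\log^2n}+n^ne^{-n^2}\le1,
\]
so $g$ is a cost. Let $F:=(\chi_n-k^*-a^2)_+$ and let $\mathcal E$ be the event that $S$ is not admissible. Then $g(S)\le AF+A(L+a^2)+n^2\one_{\mathcal E}$. By (a) and (b), $n^2\P(\mathcal E)\le\P(F=0)$ for large $n$. Proposition \ref{boost} gives $\E[g(S)]\le n^{\lambda+\eps+o(1)}$. Apply Theorem \ref{varthm} to $\chi_n$ and let $\eps\downarrow0$.
\end{proof}

\subsection{Proof of Proposition \ref{alln}}
By Heckel's theorem \cite{H18}, there are integers $\bar q$ with $n/\bar q=2\log n-2\log\log n-2+o(1)$ and $\chi_n\le\bar q$ whp. Fix $\delta\in(0,1)$ and let $q\le\bar q$ be minimal with $\P(\chi_n\le q)\ge\delta$. Let $Y$ be the least number of vertices whose deletion leaves a $q$-colourable graph. The monochromatic pairs of an optimal partial colouring form a certificate for $Y$. Vertex exposure and Azuma's inequality give $\P(Y>n^{0.6})\le n^{-2}$.

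A set of at most $n$ vertices has at most $\sum_{j\le\bar q}j^n/j!\le\bar q^{\,n+1}/\bar q!$ partitions into at most $\bar q$ classes. If it has at least $n-n^{0.6}$ vertices, each such partition has at least $\frac n2(n/\bar q-1)-o(n)$ monochromatic pairs. So the expected number of proper partial $q$-colourings omitting at most $n^{0.6}$ vertices is at most
\[
\exp\Bigl((n-\bar q)\ln\bar q-\tfrac{\ln2}2\,n(n/\bar q-1)+o(n)\Bigr)=e^{o(n)}.
\]
Give these certificates a cost $o(n)$ and all others the cost $n^2$. Theorem \ref{varthm} yields $\Var(Y)=o(n)$. Since $\P(Y=0)\ge\delta$, we get $Y=o(\sqrt n)$ whp.

We finish as in Alon's argument \cite{Scott}. By Chernoff's bound, whp every set of $w\ge n^{1/8}$ vertices spans at most $w^2/3$ edges. Greedy selection then finds an independent set of order $\log n$ in any $n^{1/4}$ vertices. So the deleted vertices need only $O(Y/\log n)+n^{1/4}$ colours, and
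\[
\P(q\le\chi_n\le q+\delta\sqrt n/\log n)\ge1-\delta-o(1).
\]
Let $\delta\to0$ slowly.\qed

\section{A proof of Proposition \ref{moments}}\label{appendix}
We use colouring profiles, as in \cite{HP}. The discrete Gaussian shape of the best profile and the need to control all its sub-profiles also appear there. Two further features are needed here. We cap the number of classes of size $a-1$, and when the cap is reached we truncate the second moment. The obstruction removed by this truncation is familiar from independent sets in sparse graphs, see \cite{BH}.

Constants may depend on $\theta$. We pass to subsequences freely.

\subsection{Profiles}
Put $\gamma:=\frac12\ln2$, $d_s:=s!\,2^{\binom s2}$ and $\nu_s:=n^s/d_s$, and write $(n)_m$ for the falling factorial. Recall that $a=2\log n-2\log\log n+O(1)$, so that $\gamma a\sim\ln n$. From $\nu_a\sim\mu_a$ and $\nu_{s-1}/\nu_s=s2^{s-1}/n$ we get, for $1\le u<a$,
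\begin{equation}\label{nu}
\ln\nu_{a-u}=(\theta_n+u)\ln n+O(u^2+u\ln\ln n),\qquad\nu_{a-u}\le n^{u+1}.
\end{equation}

A partial colouring has \textit{profile} $l=(l_u)_{1\le u<a}$ if it has $l_u$ classes of size $a-u$. Put $|l|:=\sum_ul_u$ and $m(l):=\sum_u(a-u)l_u$. The expected number of proper unordered partial colourings of profile $l$ is
\[
\cZ(l):=(n)_{m(l)}\Big/\prod_ul_u!\,d_{a-u}^{\,l_u}.
\]
Define
\[
\omega(\rho):=\rho+(1-\rho)\ln(1-\rho)=\sum_{j\ge2}\frac{\rho^j}{j(j-1)},\qquad
\varphi(x):=\gamma\sum_u(u-1+\theta)x_u-\omega\Bigl(\sum_ux_u\Bigr).
\]
Stirling's formula gives $\ln((n)_m/n^m)=-n\omega(m/n)+O(\log n)$. If $l_u\le C2^{-u}n/a$ for all $u$, then also $\sum_u\ln l_u!=|l|\ln n+o(n)$. By \eqref{nu}, uniformly over such profiles,
\begin{equation}\label{leading}
\ln\cZ(l)=n\varphi(x(l))+o(n),\qquad\text{where }x_u(l):=(a-u)l_u/n .
\end{equation}

Write $\cZ_i:=\cZ(i,0,\dots,0)$ and let $K$ be the largest $i$ with $\cZ_i\ge1$. The strictly concave function $\psi(\rho):=\gamma\theta\rho-\omega(\rho)$ vanishes at $0$ and at one point $\rho^*\in(0,1)$. By \eqref{leading}, $aK/n\to\rho^*$. The inequalities $\omega(\rho)\ge\rho^2/2$ and $-\ln(1-\rho)\ge2\omega(\rho)/\rho$ show that
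\begin{equation}\label{rho}
\rho^*\le2\gamma\theta\qquad\text{and}\qquad(1-\rho^*)^a\le n^{-2\theta+o(1)}.
\end{equation}
The ratio $\cZ_{i+1}/\cZ_i=(n-(a-1)i)_{a-1}/((i+1)d_{a-1})$ decreases in $i$. Hence
\begin{equation}\label{ratio}
\cZ_i\ge1\ \text{ for }i\le K,\qquad\cZ_{i+1}/\cZ_i\le n^{-\theta+o(1)}\ \text{ for }i\ge(1-o(1))K.
\end{equation}

\subsection{The limit shape}
Let $B>0$. We call a probability vector $\zeta=(\zeta_u)_{u\ge1}$ a \textit{$B$-shape} if $\zeta_2\ge B\zeta_1/4$ and $\zeta_u=B2^{-u}\zeta_{u-1}$ for $u\ge3$. Its mean is $T:=\sum_uu\zeta_u$.

\begin{lemma}\label{shape}
Let $\zeta$ be a $B$-shape.
\begin{enumerate}[{\normalfont(a)}]
\item $T\ge\log B-0.51$. If $B=1$, then $T\le2.2$.
\item Suppose that $T=1+1/\gamma-\theta$ and $0<\zeta_1\le\rho^*$. Then $\zeta_1\le1/6$. Moreover, $\varphi(x)>0$ for all $0\le x\le\zeta$ other than $0$, $\zeta$ and, if $\zeta_1=\rho^*$, the point $(\zeta_1,0,0,\dots)$.
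\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $b:=\log B-\frac12$ and $g_u:=2^{-(u-b)^2/2}$ for $u\in\mathbb Z$, so that $g_u/g_{u-1}=B2^{-u}$. With $\zeta_u:=0$ for $u\le0$, the ratio $\zeta_u/g_u$ is nondecreasing. Thus
\[
T\ge\sum_uug_u\Big/\sum_ug_u=b+\frac{\Theta'(b)}{\Theta(b)\ln2},\qquad\Theta(b):=\sum_ug_u .
\]
By Poisson summation, $\Theta(b)$ is proportional to $1+2\sum_{j\ge1}e^{-2\pi^2j^2/\ln2}\cos(2\pi jb)$. Hence $T\ge b-0.01$. If $B=1$, then $T\le2+\sum_{j\ge1}j8^{-j}<2.2$.

(b) We have $T\ge1/\gamma>2.88$. If $B\ge8$, then $\zeta_3\ge\zeta_2\ge2\zeta_1$ and $\zeta_4\ge\zeta_1$, so $\zeta_1\le1/6$. If $B<8$, then
\[
T-3\le-2\zeta_1+\zeta_2\bigl(-1+\tfrac12+\tfrac28+\tfrac3{64}+\tfrac4{1024}+\cdots\bigr)\le-2\zeta_1,
\]
so $\zeta_1\le0.06$.

Now let $\rho:=\sum_ux_u\in(0,1)$ and note that $\varphi(x)\ge\psi(\rho)+\gamma(\rho-x_1)$. For $\rho\le\zeta_1$ this is positive unless $x_1=\rho=\zeta_1=\rho^*$.

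For $\zeta_1<\rho\le\frac12$ we use the concave lower bound $\psi(\rho)+\gamma(\rho-\zeta_1)$. It is nonnegative at $\rho=\zeta_1$. By \eqref{rho}, its value at $\rho=\frac12$ is
\[
\tfrac32\gamma-\tfrac12+\tfrac12\gamma\theta-\gamma\zeta_1\ge\tfrac32\gamma-\tfrac12-(\gamma-\tfrac14)\zeta_1>0.019-0.017>0 .
\]

For $\rho>\frac12$, put $\sigma:=1-\rho$ and consider the probability vector $\xi:=(\zeta-x)/\sigma$. Since $\varphi(\zeta)=0$ and $\gamma(u-1+\theta)=\gamma(u-T)+1$, we have
\[
\varphi(x)=\sigma\Bigl(\ln\frac1\sigma-\gamma\sum_u(u-T)\xi_u\Bigr).
\]
The recursion gives $\sum_u2^u\zeta_u\le4+B$. Since $2^T\ge e^2$, part (a) yields $\sum_u2^{u-T}\zeta_u\le4e^{-2}+2^{0.51}<2$. By Jensen's inequality,
\[
\gamma\sum_u(u-T)\xi_u<\tfrac12\ln(2/\sigma)\le\ln(1/\sigma).\qedhere
\]
\end{proof}

\subsection{The reference profile and the first moment}
For $B\in[1,32]$ put $z:=a2^a/B$ and
\[
\tilde\kappa_u:=yz^{a-u}/d_{a-u},\qquad\kappa_1:=\min(\tilde\kappa_1,K),\qquad\kappa_u:=\tilde\kappa_u\quad(2\le u<a).
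\]
Here $y>0$ is determined by $\sum_u(a-u)\kappa_u=n$, and it depends continuously on $B$. We have $\tilde\kappa_u/\tilde\kappa_{u-1}=(1-\frac{u-1}a)B2^{-u}$. Since $0<\rho^*<1$, it follows that $\kappa_1$, $\tilde\kappa_1$ and $\kappa_2$ have order $n/a$, and that
\begin{equation}\label{tails}
\kappa_u\le C2^{5u-u^2/2}n/a,\qquad\ln y\sim-\gamma a^2 .
\end{equation}
Every subsequential limit $\zeta$ of $x(\kappa)$ is thus a shape, for the limiting value of $B$, with $0<\zeta_1\le\rho^*$. As in \eqref{leading}, along such a subsequence
\[
\Phi(B):=\ln n!+\sum_u\kappa_u\ln\frac e{\kappa_ud_{a-u}}=n\bigl(\gamma(T-1+\theta)-1\bigr)+o(n).
\]
By Lemma \ref{shape}(a), $\Phi(1)<0<\Phi(32)$ for large $n$. We fix $B=B(n)$ with $\Phi(B)=0$ and define
\[
k^*:=\sum_u\kappa_u .
\]
We may assume that $x(\kappa)\to\zeta$. Then Lemma \ref{shape}(b) applies to $\zeta$. We speak of the \textit{critical case} if $\zeta_1=\rho^*$.

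\begin{proof}[Proof of Proposition \ref{moments}(a)]
Call a partition admissible if it has at most $K+L$ classes of size $a-1$ and at most $2aL$ vertices in classes of size at least $a$. A proper inadmissible partition yields $K+L+1$ disjoint independent $(a-1)$-sets or $L$ disjoint independent $a$-sets. By \eqref{ratio}, this has probability at most $\cZ_{K+L+1}+\mu_a^L/L!\le2e^{-L}$.

The expected number of proper partitions with $q_s$ classes of size $s$, for $1\le s\le n$, is $n!/\prod_sq_s!\,d_s^{q_s}$. Let $\tau:=\kappa_1/\tilde\kappa_1\le1$. For admissible partitions with $q$ classes,
\[
1\le y^{-q}z^{-n}\prod_s(yz^s)^{q_s}\cdot\tau^{q_{a-1}-K-L}\cdot z^{2aL-\sum_{s\ge a}sq_s}.
\]
We insert this factor and then sum over all $(q_s)$ without constraint. The expectation in question is at most
\[
n!\,y^{-q}z^{2aL-n}\tau^{-K-L}\exp\Bigl(k^*+\sum_{s\ge a}y/d_s\Bigr)\le e^{\Phi(B)+1}y^{k^*-q}\tau^{-L}z^{2aL}.
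\]
Here we used $\Phi(B)=\ln n!+k^*-k^*\ln y-n\ln z-K\ln\tau$, which holds because $\tau=1$ or $\kappa_1=K$. Since $\tau$ is bounded below and $z\le n^2$, the claim follows from \eqref{tails}.
\end{proof}

\subsection{Colourings that share whole classes}
Let $k_u:=\lfloor\kappa_u\rfloor$. The profile $k$ leaves at most $a^2$ vertices uncoloured, and $k_u=0$ unless $u=O(\sqrt{\log n})$. From now on only such $u$ occur. Rounding changes each summand of $\Phi$ by $O(\log^2n)$, so $\ln\cZ(k)=O(\log^3n)$.

For integer profiles $0\le l\le k$, put
\[
W(l):=\frac{Q(n-m(l))}{\cZ(l)}\prod_u\binom{k_u}{l_u}^2,\qquad Q(m'):=\max(1,n^{0.9}/m')^{m'},\quad Q(0):=1.
\]
Up to the factor $Q$, which will pay for small intersections, this is the second moment term for a common sub-colouring of profile $l$. Let $H:=n^{1-\theta/4}$. We call $l$ \textit{exceptional} if we are in the critical case, $k_1-l_1\le H$ and $m(l)\le n/2$.

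\begin{lemma}\label{diag}
Uniformly in $0\le l\le k$,
\[
\ln W(l)\le n^{1-\theta+o(1)}+2(k_1-l_1)\ln n\cdot\one\{l\text{ is exceptional}\}.
\]
\end{lemma}

\begin{proof}
It suffices to treat sequences $l=l(n)$ with $x(l)\to x$. Write $m:=m(l)$. If $\varphi(x)>0$, then $W(l)\le1$ by \eqref{leading}, because $Q(n-m)4^{|k|}=e^{o(n)}$. Lemma \ref{shape}(b) leaves three cases.

\textit{Case $x=0$.} Here $Q(n-m)=1$ and $(1-m/n)^a=n^{-o(1)}$. By $(n)_m\ge(n-m)^m$ and \eqref{nu},
\[
W(l)\le\prod_u\frac1{l_u!}\Bigl(\frac{k_u^2}{\nu_{a-u}(1-m/n)^a}\Bigr)^{l_u}\le\exp(n^{1-\theta+o(1)}).
\]

\textit{Case $x=(\zeta_1,0,\dots)$ with $\zeta_1=\rho^*$.} Again $Q(n-m)=1$. Since $\zeta_1\le1/6$, we have $(1-m/n)^a\ge n^{-0.6}$. Put $j:=k_1-l_1=o(K)$. Treating the indices $u\ge2$ as above and using \eqref{ratio}, we get
\[
W(l)\le\binom{k_1}j^2\cZ_{l_1}^{-1}\exp(n^{1-\theta})\le\binom{k_1}j^2n^{-(\theta-o(1))j}\exp(n^{1-\theta}).
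\]
If $j>H$, then $\binom{k_1}j\le(en^{\theta/4})^j$ and the claim follows. Otherwise $l$ is exceptional, and we use $\binom{k_1}j\le n^j$.

\textit{Case $x=\zeta$.} Put $j:=k-l$ and $m':=n-m=o(n)$. We have $\cZ(k)/\cZ(l)=(m')_{m(j)}/\prod_u(k_u)_{j_u}d_{a-u}^{j_u}$, so \eqref{nu} gives
\[
W(l)\le Q(m')\,\cZ(k)^{-1}(m'/n)^{m(j)}\,n^{\sum_u(u+2)j_u}.
\]
If $m'\le a^3$, then $\ln W(l)\le O(\log^5n)$. Otherwise $m(j)\sim m'\sim a|j|$. By \eqref{tails} and Jensen's inequality, $\bar u:=\sum_uuj_u/|j|$ satisfies
\[
2^{\bar u^2/4}\le|j|^{-1}\sum_uk_u2^{u^2/4}\le Cn/m'.
\]
Thus $\sum_u(u+2)j_u\ln n=o(m'\ln(n/m'))$. Also $\ln Q(m')\le0.9\,m'\ln(n/m')$. Hence $W(l)\le\cZ(k)^{-1}$ for large $n$.
\end{proof}

\subsection{Truncation}
From now on, a colouring is an ordered partial colouring of profile $k$. Let $V^{(1)}(c)$ be the union of the classes of size $a-1$ of a colouring $c$, and put $J:=\lceil120/\theta\rceil$. In the critical case, an $(a-1)$-set is \textit{$c$-remote} if it has fewer than $J$ vertices in $V^{(1)}(c)$. Outside the critical case no set is remote.

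\begin{lemma}\label{remote}
There is an integer $f\le n^{\lambda+o(1)}$ such that, given that $c$ is proper, there are at most $f$ independent $c$-remote sets with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $U$ be a uniform $(a-1)$-set and let $R(U)$ count its $c$-monochromatic pairs. The conditional expectation of the number of independent remote sets is $\mu_{a-1}\E[2^{R(U)}\one\{U\text{ remote}\}]$. By \eqref{rho},
\[
\P(U\text{ remote})\le a^J(1-\rho^*+o(1))^{a-J}\le n^{-2\theta+o(1)}.
\]
A remote set meets each class in at most $a-2$ vertices. Disjoint sets of sizes $r_1,r_2,\dots$ all lie in $U$ with probability at most $\prod_i(a)_{r_i}/(n)_{r_i}$. Summing over the possible intersections of size at least two gives
\[
\E[2^{R(U)}\one\{U\text{ remote}\}]\le\P(U\text{ remote})+\exp\Bigl(n\sum_{r=2}^{a-2}\binom ar^2\mu_r^{-1}\Bigr)-1 .
\]
Each summand is at most $n^{-2+o(1)}$. For $r\le1.6\log n$, this follows from the bound $(a^22^{r/2}/(n-a))^r$ by separating $r\le20$ from $r>20$. For $r=a-u>1.6\log n$, use $\binom ar\le a^u$ and $\mu_{a-u}\ge n^{2+0.6(u-2)}$.

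The conditional expectation is therefore at most $n^{1-\theta+o(1)}+n^{\theta+o(1)}$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{The second moment}
Let $Z$ count the proper colourings $c$ with at most $f$ independent $c$-remote sets. If $Z>0$, then $\chi_n\le k^*+a^2$. Call two colourings \textit{compatible} if each has at most $f$ classes that are remote for the other. Any two colourings counted by $Z$ are compatible.

Let $c=(V_i)$ and $c'=(V'_j)$ be independent uniform colourings, and put $R:=\sum_{i,j}\binom{|V_i\cap V_j'|}2$. By Lemma \ref{remote} and the Cauchy--Schwarz inequality,
\begin{equation}\label{second}
\P(Z>0)^{-1}\le\E[Z^2]/\E[Z]^2\le4\,\E[2^R\one\{c,c'\text{ compatible}\}].
\end{equation}
To prove Proposition \ref{moments}(b), we bound the right side by $\exp(n^{\lambda+o(1)})$.

A cell $V_i\cap V_j'$ is \textit{large} if it has at least $1.6\log n$ vertices. Each class contains at most one large cell. A large cell is \textit{defective} if $V_i\ne V_j'$. Let $h_{uvr}$ count the large cells of size $r$ with $|V_i|=a-u$ and $|V'_j|=a-v$. Let $\Delta$ be the number of defective cells, and put
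\[
l_u:=\sum_{v,r}h_{uvr},\qquad l'_v:=\sum_{u,r}h_{uvr},\qquad m:=\sum_{u,v,r}rh_{uvr},\qquad m':=n-m.
\]
There are $e^{O(\log^4n)}$ arrays $h$, so it suffices to bound the contribution of each one to \eqref{second}. By symmetry we may assume that $l_1'\le l_1$.

Fix $c$. A \textit{pattern} $\cP$ is a possible list of large cells: a set of triples $(i,j,C)$ with $C\subseteq V_i$, with distinct $i$'s and distinct $j$'s. Let $\cA_\cP$ be the event that $C\subseteq V'_j$ for all its triples. Counting the choices of indices and of sets gives
\begin{equation}\label{Wh}
\Sigma(h):=\sum_{\cP\text{ of type }h}\P(\cA_\cP)\prod_{\cP}2^{\binom{|C|}2}=\frac{\prod_u(k_u)_{l_u}(k_u)_{l'_u}}{(n)_m}\prod_{u,v,r}\frac{\bigl[\binom{a-u}r\binom{a-v}rd_r\bigr]^{h_{uvr}}}{h_{uvr}!}.
\end{equation}
Given $\cA_\cP$, the $m'$ remaining vertices are distributed uniformly over the $m'$ remaining places of $c'$, including the places for uncoloured vertices. Let $R'$ be the sum of $\binom r2$ over the cells that the remaining vertices form, restricted to sizes $r<1.6\log n$. If $\cP$ is the exact list of large cells, then $R=\sum_\cP\binom{|C|}2+R'$.

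\begin{lemma}\label{small}
$\E[2^{1.1R'}\mid\cA_\cP]\le Q(m')e^{O(a^4)}$.
\end{lemma}

\begin{proof}
Let $D:=\max(m',n^{0.9})$. Any $q\le m'$ given remaining vertices fall into prescribed classes of $c'$ with probability at most
\[
a^q/(m')_q\le(ea/m')^q\le Q(m')(ea/D)^q.
\]
There are at most $D^2a^r$ ways to choose $r$ remaining vertices within one class of $c$, together with a class of $c'$ that has a remaining place. Summing over all possible lists of cells, we bound the expectation by
\[
Q(m')\exp\Bigl(\sum_{2\le r<1.6\log n}D^2\bigl(ea^22^{0.55r}/D\bigr)^r\Bigr).
\]
The term $r=2$ is $O(a^4)$, and the terms $3\le r\le200$ are $o(1)$. Since $2^{0.55r}\le n^{0.88}$, each further term is at most $n^{2-0.019r}\le1$.
\end{proof}

The next lemma compares cells of mixed sizes with a geometric mean of two diagonal terms. We recall a comparison of this kind from S.~Petkov's work on the gap between the chromatic and cochromatic numbers.

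\begin{lemma}\label{large}
$\Sigma(h)Q(m')\le\sqrt{W(l)W(l')}\,\exp(-\Delta+n^{1/2+o(1)})$.
\end{lemma}

\begin{proof}
Put $\Pi(i):=(n)_i/Q(n-i)$. Since $Q(x)\le\max(1,n^{0.9}/x)\,Q(x-1)$, we have $\Pi(i+1)\le n\Pi(i)$. By \eqref{Wh},
\[
\frac{\Sigma(h)Q(m')}{\sqrt{W(l)W(l')}}=\frac{\sqrt{\Pi(m(l))\Pi(m(l'))}}{\Pi(m)}\cdot\frac{\prod_u\sqrt{l_u!\,l'_u!}}{\prod_{u,v,r}h_{uvr}!}\prod_{u,v,r}\Biggl[\frac{\binom{a-u}r\binom{a-v}rd_r}{\sqrt{d_{a-u}d_{a-v}}}\Biggr]^{h_{uvr}}.
\]
Let $\delta=\delta_{uvr}:=(a-u-r)+(a-v-r)$, which is positive exactly for defective cells. The first factor is at most $\prod n^{\delta h_{uvr}/2}$. Further,
\[
\prod_u\frac{\sqrt{l_u!\,l'_u!}}{h_{u,u,a-u}!}\le n^\Delta,\qquad\binom sr\le a^{s-r},\qquad\frac{d_s}{d_r}\ge2^{r(s-r)}\quad(r\le s\le a).
\]
So the ratio is at most
\[
\prod_{\delta\ge1}\frac{(n\eta_{uvr})^{h_{uvr}}}{h_{uvr}!}\le\exp\Bigl(-\Delta+en\sum_{\delta\ge1}\eta_{uvr}\Bigr),\qquad\eta_{uvr}:=(a^2n2^{-r})^{\delta/2}.
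\]
If $\delta=1$, then $r\ge a-O(\sqrt{\log n})$ and $\eta_{uvr}=n^{-1/2+o(1)}$. If $\delta\ge2$, then $\eta_{uvr}\le a^2n^{-0.6}$. The sum has at most $a^3$ terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}(b)]
Apply H\"older's inequality given $\cA_\cP$, with exponents $1.1$ and $11$. By Lemmas \ref{small} and \ref{large}, the contribution of $h$ to \eqref{second} is at most
\begin{equation}\label{contrib}
\exp(-\Delta+n^{1/2+o(1)})\sqrt{W(l)W(l')}\;\max_{\cP\text{ of type }h}\P(c,c'\text{ compatible}\mid\cA_\cP)^{1/11}.
\end{equation}
By Lemma \ref{diag}, this is at most $\exp(n^{\lambda+o(1)})$ if neither $l$ nor $l'$ is exceptional, and also if $\Delta\ge2H\ln n$.

Otherwise we are in the critical case, with $\Delta<2H\ln n$ and $m'\ge n/2$. Since $l_1'\le l_1$, we also have $k_1-l_1\le H$. Put $j:=k_1-l_1'\ge k_1-l_1$. Lemma \ref{diag} gives
\[
\sqrt{W(l)W(l')}\le n^{2j}\exp(n^{1-\theta+o(1)}),
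\]
which suffices if $j\le f$.

Suppose that $j>f$. The set $U$ of remaining vertices in $V^{(1)}(c)$ satisfies
\[
|U|\le a(k_1-l_1+\Delta)\le3aH\ln n,
\]
and so $a|U|/m'\le n^{-\theta/5}$. Exactly $j$ classes of $c'$ of size $a-1$ do not occur in $\cP$, and they consist of remaining vertices. Compatibility forces at least $j-f$ of them to contain at least $J$ vertices of $U$ each. Consequently,
\[
\P(c,c'\text{ compatible}\mid\cA_\cP)\le2^j(a|U|/m')^{J(j-f)}\le2^jn^{-24(j-f)}.
\]
The eleventh root of this is at most $n^{3f-2j}$. Since $f\le n^{\lambda+o(1)}$, the quantity \eqref{contrib} is again at most $\exp(n^{\lambda+o(1)})$. By \eqref{second}, the proof is complete.
\end{proof}

\end{document}
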